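\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rek}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}

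\begin{document}

\title{Non-vanishing on the edge of the critical strip\\ for $L$-functions of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The analytic properties of $L$-functions of motives are usually obtained from potential automorphy theorems, which need small Hodge numbers. We give an argument that works for arbitrarily large Hodge numbers. Assuming the Riemann hypothesis for Dedekind zeta functions, we prove that the $L$-function of every abelian variety over every number field has no zero on the edge of its half-plane of absolute convergence. No automorphy or analytic continuation is assumed for the abelian variety. The same holds for twists by Hecke characters, under the Riemann hypothesis for Hecke $L$-functions. In particular, for every geometrically integral variety, the normalized error term in the Lang--Weil estimate is non-positive on average over the primes. We apply this to the fourth moments of Airy sums of any rank. The argument does not exclude poles.
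\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Moments of Kloosterman and Airy sums are governed by motives, and their variation with the prime is studied through $L$-functions. For the symmetric powers of the classical Kloosterman sums, Fres\'an, Sabbah, and Yu \cite{FSY} showed that all Hodge numbers are $0$ or $1$. They then obtained the meromorphic continuation from the potential automorphy theorem of Patrikis--Taylor \cite{PT}. Related cases are treated in \cite{SY,QinL,LTY}. Qin \cite{Qin} computed Hodge numbers in higher rank and found that they usually exceed $1$. This leaves a general question: what can be proved about the $L$-function of a motive with large Hodge numbers?

The simplest such motives come from abelian varieties. Let $A$ be an abelian variety of dimension $g$ over a number field $F$, so that $\HH^1(A)$ has Hodge numbers $(g,g)$. At a prime $\p$ of good reduction, write the trace of Frobenius on $\HH^1(A)$ as $\lambda_A(\p)\sqrt{\N\p}$. Then $\lambda_A(\p)\in[-2g,2g]$. For a unitary Hecke character $\psi$ of $F$, the Euler product $L(A\otimes\psi,s)$ converges absolutely for $\re s>3/2$, and
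\begin{equation}\label{eq:logL}
\log L\bigl(A\otimes\psi,\tfrac32+z\bigr)=\sum_\p\frac{\lambda_A(\p)\psi(\p)}{\N\p^{1+z}}+O(1)\qquad(\re z>0).
\end{equation}
Here and below, we omit the finitely many bad primes.

The analog of the theorem of Hadamard and de la Vall\'ee Poussin would say that there is no zero on the line $\re s=3/2$. This is one of the analytic inputs required by the Sato--Tate conjecture, see \cite[Ch.\,8]{Serre}. It is classical when $A$ has complex multiplication. The other known cases rest on potential automorphy and the theorem of Jacquet--Shalika \cite{JS}. They include elliptic curves over CM fields \cite{ACC} and abelian surfaces over totally real fields \cite{BCGP}. For a curve $C/\Q$ of genus at least $3$ whose Jacobian has no extra endomorphisms, we know of no earlier result that rules out $\#C(\F_p)\geq p+\sqrt p$ for all large $p$, even under the Riemann hypothesis for Dedekind zeta functions.

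\subsection{Main theorem}

For a finite extension $K/F$, put $\psi_K=\psi\circ\N_{K/F}$. We use the following hypothesis, in which $A$ does not appear.

\medskip
\noindent$(\mathrm{RH}_\psi)$\quad The Riemann hypothesis holds for the Dedekind zeta functions of all number fields, and for the Hecke $L$-functions $L(\psi_K,s)$ of all finite extensions $K/F$.
\medskip

If $\psi$ has finite order, the second condition follows from the first by class field theory.

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety over a number field $F$, and let $\psi$ be a unitary Hecke character of $F$. Assume $(\mathrm{RH}_\psi)$.
\begin{enumerate}
\item As $\delta\to0^+$, every limit point of
\[
\frac1{\log(1/\delta)}\sum_\p\frac{\lambda_A(\p)\psi(\p)}{\N\p^{1+\delta}}
\]
is a non-negative real number.
\item For every $t\in\mathbb{R}$ and $\varepsilon>0$, we have
\[
\bigl|L\bigl(A\otimes\psi,\tfrac32+\delta+it\bigr)\bigr|\geq\delta^{\varepsilon}
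\]
for all sufficiently small $\delta>0$. In particular, if $L(A\otimes\psi,s)$ extends meromorphically to a point of the line $\re s=3/2$, then it does not vanish there.
\end{enumerate}
\end{thm}

The theorem has the following consequence for counting points.

\begin{cor}\label{cor:LW}
Assume the Riemann hypothesis for Dedekind zeta functions. Let $V$ be a geometrically integral variety of dimension $n\geq1$ over $F$. Choose a model over $\OO_F$ and write $\#V(\F_\p)=\N\p^n+e(\p)\,\N\p^{n-1/2}$.
\begin{enumerate}
\item We have
\[
\limsup_{\delta\to0^+}\frac1{\log(1/\delta)}\sum_\p\frac{e(\p)}{\N\p^{1+\delta}}\leq0.
\]
In particular, for each $\varepsilon>0$, the primes with $e(\p)\leq\varepsilon$ have positive lower Dirichlet density.
\item For every ray class $\mathfrak{c}$ of $F$, we have
\[
\sum_{\p\in\mathfrak{c}}\frac{e(\p)}{\N\p^{1+\delta}}-\sum_{\p\in\mathfrak{c}^{-1}}\frac{e(\p)}{\N\p^{1+\delta}}=o\bigl(\log(1/\delta)\bigr).
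\]
\end{enumerate}
\end{cor}

The fourth moments of Airy sums give a family of examples with unbounded Hodge numbers. For $n\geq3$, let
\[
\mu_n(p)=\frac1{p^3(p-1)}\sum_{b\in\F_p^\times}\sum_{a\in\F_p}\Bigl|\sum_{x\in\F_p}\exp\bigl(2\pi i\,b(x^{n+1}-ax)/p\bigr)\Bigr|^4
\]
be the normalized fourth moment, averaged over the nontrivial additive characters. Put $c_n=2$ for odd $n$ and $c_n=3$ for even $n$. We will see that $\mu_n(p)$ tends to $c_n$, with an error governed by a smooth plane curve of degree $n+1-c_n$.

\begin{cor}\label{cor:Airy}
Assume the Riemann hypothesis for Dedekind zeta functions. For every $n\geq3$, both conclusions of Corollary~\ref{cor:LW} hold for $e(p)=\sqrt p\,(\mu_n(p)-c_n)$.
\end{cor}

\begin{rek}
These results fall short of the expected picture in three ways. First, they are conditional. A zero-free half-plane, such as the one announced in \cite{Liu}, is not enough for our proof. Second, we neither continue the $L$-function nor exclude poles on the edge, so we do not show that the limit in Theorem~\ref{thm:main} is $0$. Remark~\ref{rek:poles} describes what is missing. Third, we only treat motives of the form $\HH^1(A)\otimes\psi$. We prove nothing about a general symmetric power moment of Kloosterman sums.
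\end{rek}

\subsection{Sketch of the proof}

We describe the case $F=\Q$ and $\psi=1$.

\begin{itemize}
\item Let $Y$ be a geometrically integral surface. Two equations with random integer coefficients cut out a closed point of $Y$, with residue field $K$. A given point of $Y(\F_p)$ should satisfy both equations with probability $p^{-2}$. So $K$ should have $\#Y(\F_p)/p^2$ primes of norm $p$ on average.

\item An excess of points on $Y$ thus produces an excess of primes in $K$. By the explicit formula and the Riemann hypothesis for $\zeta_K$, this excess is bounded above in terms of the discriminant $D_K$.

\item The main step is to obtain the required equidistribution for all $p\leq X$ while keeping $\log|D_K|\leq C\log X+O_Y(1)$, where \emph{$C$ does not depend on $Y$}. Few points of $Y(\F_p)$ lie on a curve of small height. At all other points, a sum--product estimate shows that functions of small height take every value in $\F_p$.

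\item We deduce that the average normalized Lang--Weil error of $Y$ is bounded above by a constant independent of $Y$ (Theorem~\ref{thm:uniform}). For a complete intersection surface in $A^m\times\mathbb{P}^2$, this error is $-m\lambda_A(p)+O(p^{-1/2})$. Letting $m\to\infty$ removes the constant.
\end{itemize}

Several ingredients have precedents. Positivity in the explicit formula underlies the bounds for discriminants and conductors in \cite{Odlyzko,Mestre}. Point counts on the total space of a family enter the averaged explicit formula in the work of Michel \cite{Michel} and Silverman \cite{Silverman} on ranks. The closest work in method is that of Breuillard--Varj\'u \cite{BV}, who average the prime ideal theorem over random polynomials under the same hypothesis. Following Konyagin \cite{Konyagin}, they treat roots of small polynomials as exceptional residues. The sum--product estimate is due to Glibichuk--Konyagin \cite{GK}. Removing a constant by taking powers is modeled on Deligne's argument in \cite{Deligne}.

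\subsection{Organization of the paper}

In Section~\ref{sec:Hecke}, we state the consequence of the explicit formula that we need. In Section~\ref{sec:fields}, we construct number fields from a surface and control their discriminants and Galois groups. In Section~\ref{sec:counting}, we count their primes on average. These two sections are unconditional. We prove the results stated above in Section~\ref{sec:proof}.

\section{Properties of Hecke $L$-functions}\label{sec:Hecke}

\subsection{Notation}

We fix $F$ and $\psi$, and put $\kappa=[F:\Q]$. We use parameters $T\geq2$ and $t\in[-1,1]$, and write $X=e^T$. All estimates are uniform in $T$ and $t$. Implied constants may depend on $F$ and $\psi$. Let
\[
\phi(y)=\max\Bigl(0,1-\frac{|y|}T\Bigr),\qquad
\widehat\phi(\xi)=\int_{\mathbb{R}}\phi(y)e^{i\xi y}\,\mathrm{d}y=T\Bigl(\frac{\sin(T\xi/2)}{T\xi/2}\Bigr)^2,
\]
and for a prime $\p$ of $F$ let
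\[
W(\p)=\frac{\log\N\p}{\sqrt{\N\p}}\,\phi(\log\N\p)\,\re\bigl(\psi(\p)\N\p^{-it}\bigr).
\]
We set $\psi(\p)=0$ at ramified primes. The symbol $\sum'$ denotes a sum over the primes $\p$ of $F$ whose norm is a prime number $p$. For such $\p$ and a finite extension $K/F$, let $r_K(\p)$ be the number of primes of $K$ above $\p$ with norm $p$. For any number field $L$, let $n_L(p^j)$ be the number of ring homomorphisms $\OO_L\to\F_{p^j}$, and let $D_L$ be the discriminant.

\subsection{The explicit formula}

We assume $(\mathrm{RH}_\psi)$ for the rest of this section. For a finite extension $K/F$, put
\[
Z(K)=\sum_\gamma\widehat\phi(\gamma-t)\ \geq0,
\]
where $\frac12+i\gamma$ runs over the nontrivial zeros of $L(\psi_K,s)$, with multiplicity. Weil's explicit formula \cite{Weil} gives
\begin{equation}\label{eq:explicit}
Z(K)=\log|D_K|+\Pi(K)-2\re\sum_{\PP}\sum_{j\geq1}\frac{\psi_K(\PP)^j\log\N\PP}{\N\PP^{j(1/2+it)}}\,\phi(j\log\N\PP)+O\bigl([K:\Q]\bigr).
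\end{equation}
The polar term $\Pi(K)$ vanishes unless $\psi_K=|\cdot|^{i\tau}$ for some real $\tau$. In that case, it depends only on $\tau$, $t$, and $T$. The error term contains the conductor of $\psi_K$, which divides the extension to $\OO_K$ of that of $\psi$. It also contains the archimedean terms. Each of those is $O(1)$, because the archimedean parameters of $\psi_K$ are bounded in terms of $\psi$ and $\int\widehat\phi(\xi)\log(2+|\xi|)\,\mathrm{d}\xi=O(1)$.

\begin{lem}\label{lem:Mertens}
Let $L$ be a number field of degree at most $d$ with $\log|D_L|\leq cT$. Then for $y\geq1$,
\[
\sum_{p\leq y}n_L(p)\frac{\log p}p\leq\log y+O_{c,d}(\log T).
\]
\end{lem}

\begin{proof}
The primes $p\leq T^4$ contribute $O_d(\log T)$. The conditional prime ideal theorem \cite{LO} gives
\[
\sum_{p\leq x}n_L(p)\log p\leq x+O_{c,d}\bigl(T\sqrt x\log^2x\bigr)\qquad(x\geq2).
\]
We conclude by partial summation over $p>T^4$.
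\end{proof}

The squares of primes in \eqref{eq:explicit} must be bounded by a multiple of $T$ that does not grow with $[K:\Q]$. For this, we impose a condition on the Galois group.

\begin{defn}\label{def:generic}
Let $\nu\leq\kappa$ be the number of orbits of $\Gal(\overline\Q/\Q)$ on the ordered pairs of embeddings $F\to\overline\Q$. A finite extension $K/F$ is \emph{generic} if $[K:F]\geq3$ and there are at most $\nu$ orbits on the ordered pairs of distinct embeddings $K\to\overline\Q$.
\end{defn}

\begin{prop}\label{prop:explicit}
There is a constant $C_0$, depending only on $F$ and $\psi$, with the following property. If $K/F$ is generic, $[K:\Q]=d$, and $\log|D_K|\leq cT$, then
\[
\Bigl|Z(K)+2\sideset{}{'}\sum_\p\bigl(r_K(\p)-1\bigr)W(\p)\Bigr|\leq\log|D_K|+C_0T+O_{c,d}(\log T).
\]
\end{prop}

\begin{proof}
Every pair of embeddings of $F$ extends to a pair of distinct embeddings of $K$. So exactly one orbit lies above each of the $\nu$ orbits in Definition~\ref{def:generic}. Looking above the diagonal, we see that $\Gal(\overline\Q/F)$ is $2$-transitive on the $F$-embeddings of $K$. As $[K:F]\geq3$, it follows that $K/F$ has no nontrivial abelian subextension. The norm is therefore surjective on id\`ele class groups, and $\Pi(K)=\Pi(F)$.

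We subtract \eqref{eq:explicit} for $F$ from \eqref{eq:explicit} for $K$, and the polar terms cancel. Since $\widehat\phi(\xi)\leq T\min(1,\xi^{-2})$, we have $Z(F)\leq c_\psi T$ for a constant $c_\psi$ depending only on $F$ and $\psi$.

Now group the terms according to the prime power $\N\PP^j$. The primes give the sum in the statement, up to $O_d(1)$ from those at which $\psi$ ramifies. The cubes and higher powers give $O_d(1)$. The squares give, in absolute value, at most
\begin{equation}\label{eq:squares}
2\sum_{p\leq\sqrt X}\bigl(n_K(p^2)+\kappa\bigr)\frac{\log p}p.
\end{equation}

There are at most $\kappa$ orbits on the unordered pairs of distinct embeddings of $K$. Let $L_1,L_2,\ldots$ be the corresponding number fields. They have degree at most $d^2$ and are unramified outside $D_K$, so $\log|D_{L_i}|\ll_{c,d}T$. An embedding fixed by the square of a Frobenius element is either fixed by that element or lies in one of its $2$-cycles. Hence,
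\[
n_K(p^2)\leq n_K(p)+2\sum_in_{L_i}(p)\qquad(p\nmid D_K).
\]
The primes dividing $D_K$ contribute $O_{c,d}(\log T)$ to \eqref{eq:squares}, as one sees by separating $p\leq T$ from $p>T$. By Lemma~\ref{lem:Mertens}, the sum \eqref{eq:squares} is at most $(1+3\kappa)T+O_{c,d}(\log T)$. We take $C_0=c_\psi+1+3\kappa$.
\end{proof}

\section{Number fields attached to a surface}\label{sec:fields}

\subsection{Affine models}\label{subsec:models}

Every geometrically integral surface over $F$ is birational to a hypersurface $f(u,v,w)=0$, where $f$ is absolutely irreducible. Let $r$ be the total degree of $f$. After a linear change of variables and a rescaling of $w$, we may assume that $f\in\OO_F[u,v,w]$ and that the coefficient of $w^r$ is $1$. We fix such an $f$ and put
\[
R=\OO_F[u,v,w]/(f),\qquad Y=\Spec R.
\]
From now on, implied constants and the meaning of ``large'' may depend on $f$. Constants that are written out do not.

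The monomials $u^iv^jw^l$ with $l<r$ form an $\OO_F$-basis of $R$. Multiplying them by a $\Z$-basis of $\OO_F$ containing $1$, we get a $\Z$-basis of $R$. Let $\|\cdot\|$ be the maximum norm in this basis. Let $R_e$ be the image in $R$ of the polynomials of total degree at most $e$. It is spanned by the basis elements with $i+j+l\leq e$, and $R_eR_{e'}\subset R_{e+e'}$. Put
\[
M=\operatorname{rank}_\Z R_r,\qquad N=\operatorname{rank}_\Z R_{8r},\qquad d=256\,\kappa r^3.
\]
Since $M=\kappa\bigl(\binom{r+3}3-1\bigr)\geq\kappa r^3/6$, we have
\begin{equation}\label{eq:ratio}
d\leq1536\,M.
\end{equation}
The uniformity in $Y$ of our final estimate comes from this inequality.

\subsection{Orders and their discriminants}

For $s=(a,b)\in R_{8r}\times R_{8r}=\Z^{2N}$, we define
\[
\OO_s=R/(u^{16r}-a,\ v^{16r}-b),\qquad K_s=\OO_s\otimes\Q.
\]

\begin{lem}\label{lem:orders}
\begin{enumerate}
\item The monomials $u^iv^jw^l$ with $i,j<16r$ and $l<r$ form an $\OO_F$-basis of $\OO_s$. In particular, $\OO_s$ is free of rank $d$ over $\Z$, and $R_r\to\OO_s$ is injective.
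\item Let $H\geq1$. Suppose that $\|s\|\ll H$ and that $K_s$ is a field. Then the discriminant $\Delta_s$ of $\OO_s$ satisfies $|\Delta_s|\ll H^{10d}$. Moreover, every nonzero $c\in R_r$ satisfies
\[
1\leq|\N_{K_s/\Q}(c)|\ll(\|c\|H)^d.
\]
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} Use the graded lexicographic order with $w>u>v$. The three polynomials $f$, $u^{16r}-a$, and $v^{16r}-b$ are monic, with pairwise coprime leading monomials $w^r$, $u^{16r}$, and $v^{16r}$. So they form a Gr\"obner basis. This argument works over any ring of coefficients.

\textbf{2.} Fix an embedding $K_s\to\mathbb{C}$, and let $\rho=\max(1,|u|,|v|)$. The coefficient of $w^{r-i}$ in $f$ has degree at most $i$, so $|w|\ll\rho$. The other two equations give $\rho^{16r}\ll H\rho^{8r}$, that is, $\rho\ll H^{1/(8r)}$. The basis monomials have degree less than $33r$, so their values are $O(H^5)$. The discriminant is the square of a $d\times d$ determinant with entries of this size. Similarly, all conjugates of $c$ are $O(\|c\|H)$. Finally, $c$ is a nonzero algebraic integer by the first part.
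\end{proof}

\subsection{Galois groups}

We use Hilbert's irreducibility theorem in the following form, due to Schinzel \cite{Schinzel}. Suppose we are given finitely many irreducible polynomials in $\Q[s_1,\ldots,s_l,U]$, monic in $U$, and a nonzero $z\in\Q[s_1,\ldots,s_l]$. Then there is a congruence class in $\Z^l$ on which $z$ does not vanish and all the specialized polynomials are irreducible.

\begin{prop}\label{prop:generic}
There exist $s_0\in\Z^{2N}$ and an integer $q\geq1$ such that, for every $s\equiv s_0\pmod q$, the algebra $K_s$ is a field and the extension $K_s/F$ is generic.
\end{prop}

\begin{proof}
In this proof, we regard $Y_\Q$ as a scheme over $\Q$. Let $\mathcal{Z}\subset Y_\Q\times\mathbb{A}^{2N}_\Q$ be defined by $u^{16r}=a$ and $v^{16r}=b$, where the $2N$ coordinates of $(a,b)$ are now variables. By the proof of Lemma~\ref{lem:orders}, it is finite and free of degree $d$ over $\mathbb{A}^{2N}_\Q$. Solving for the coefficients of $1$ in $a$ and $b$ gives $\mathcal{Z}\simeq Y_\Q\times\mathbb{A}_\Q^{2N-2}$. So $\mathcal{Z}$ is integral, and its function field has degree $d$ over $\Q(s)$.

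The module $R_{8r}$ contains $1$ and generates $R$ as a ring. Hence, the evaluations at two distinct geometric points of $Y_\Q$ are linearly independent on it. Therefore, the complement of the diagonal in $\mathcal{Z}\times_{\mathbb{A}^{2N}}\mathcal{Z}$ is a bundle of affine spaces over the complement of the diagonal in $Y_\Q\times_\Q Y_\Q$. As $f$ is absolutely irreducible, the irreducible components of the latter correspond to the $\nu$ points of $\Spec(F\otimes_\Q F)$. So the Galois group of the generic fiber of $\mathcal{Z}$ has at most $\nu$ orbits on the ordered pairs of distinct points.

Choose a regular function $\theta$ on $\mathcal{Z}$ that generates its function field over $\Q(s)$. Let $P(U)=\prod_i(U-\theta_i)$ be its characteristic polynomial. Choose $h\in\Z$ such that
\[
G(U)=\prod_{i\neq j}(U-\theta_i-h\theta_j)
\]
is separable. Both polynomials lie in $\Q[s,U]$, and their formation commutes with specialization. The first is irreducible, and the second has at most $\nu$ irreducible factors. We apply Schinzel's theorem to $P$, these factors, and the discriminant of $G$. For $s$ in the resulting class, $K_s$ is a field because $P$ stays irreducible. The roots of $G$ are in Galois equivariant bijection with the ordered pairs of distinct embeddings of $K_s$, so $K_s/F$ is generic.
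\end{proof}

\section{Counting results}\label{sec:counting}

\subsection{A sum--product estimate}

The following lemma is from \cite{GK}. We include its short proof.

\begin{lem}\label{lem:sumproduct}
Let $B\subset\F_p$ have at least two elements. Let $B^+$ be the set of all $x_1+x_2+x_3-x_4-x_5-x_6$, where each $x_i$ is a product of two elements of $B$. Then $|B^+|\geq\frac12\min(|B|^2,p)$.
\end{lem}

\begin{proof}
Let $Q$ be the set of quotients $(b_1-b_2)/(b_3-b_4)$ with $b_i\in B$ and $b_3\neq b_4$. For $\xi\in Q$, multiplication by the denominator maps both $B+\xi B$ and $B+(\xi+1)B$ injectively into $B^+$.

If $Q\neq\F_p$, there is $\xi\in Q$ with $\xi+1\notin Q$. Then $|B+(\xi+1)B|=|B|^2$.

Suppose that $Q=\F_p$. The number of solutions of $b_1+\xi b_2=b_3+\xi b_4$ in $B^4$ is at most $|B|^2+|B|^4/p$ on average over $\xi$. Choose $\xi$ for which this bound holds. The Cauchy--Schwarz inequality gives $|B+\xi B|\geq(|B|^{-2}+p^{-1})^{-1}$, which suffices.
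\end{proof}

\subsection{Exceptional points}

Let $\p$ be a prime of $F$ of prime norm $p$, so that $\F_\p=\F_p$.

\begin{defn}
A point $x\in Y(\F_\p)$ is \emph{exceptional} if $c(x)=0$ for some nonzero $c\in R_r$ with $\|c\|\leq p^{1/(4M)}$.
\end{defn}

\begin{lem}\label{lem:exceptional}
Let $p$ be large.
\begin{enumerate}
\item There are $O(p^{5/4})$ exceptional points in $Y(\F_\p)$.
\item If $x\in Y(\F_\p)$ is not exceptional, then every element of $\F_p$ equals $a(x)$ for some $a\in R_{8r}$ with $\|a\|\ll p^{2/M}$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} There are $O(p^{1/4})$ possible elements $c$. Write one of them as a polynomial of degree less than $r$ in $w$. Its coefficients in $\OO_F$ have norm $O(p^{\kappa/(4M)})=O(p^{1/4})$, so $c$ is nonzero modulo $\p$. For large $p$, the reduction of $f$ is absolutely irreducible. Hence, the resultant of $f$ and $c$ with respect to $w$ is a nonzero polynomial in $\F_p[u,v]$ of bounded degree. So $c$ has $O(p)$ zeros on $Y(\F_\p)$.

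\textbf{2.} Evaluation at $x$ is injective on the elements of $R_r$ whose coordinates lie in $[0,p^{1/(4M)}]$. Their values form a set $B_0$ with $|B_0|>p^{1/4}$. Put $B_{j+1}=B_j^+$. By Lemma~\ref{lem:sumproduct}, for $p>64$ we have
\[
|B_1|\geq\sqrt p/2,\qquad|B_2|\geq p/8,\qquad|B_3|\geq p/2.
\]
Since $p$ is odd, the last inequality is strict, and so $B_3+B_3=\F_p$. By induction, each element of $B_j$ is the value at $x$ of an element of $R_{2^jr}$ of norm $O(p^{2^j/(4M)})$. The case $j=3$ gives the claim.
\end{proof}

\subsection{The average number of primes}

Put $H=\lceil X^{3/M}\rceil$, and let $s_0$ and $q$ be as in Proposition~\ref{prop:generic}. We choose the parameter at random, as
\[
s=(a,b)=s_0+q\,(y_1,\ldots,y_{2N}).
\]
Here the $y_i$ are independent, and each is a sum of $2M$ independent variables that are uniform on $\{1,\ldots,H\}$. We write $\E$ for the expectation. Every $K_s$ that occurs is a generic extension of $F$, and $\|s\|\ll H$. By Lemma~\ref{lem:orders} and \eqref{eq:ratio},
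\begin{equation}\label{eq:disc}
\log|D_{K_s}|\leq\log|\Delta_s|\leq\frac{30d}M\,T+O(1)\leq50000\,T+O(1).
\end{equation}

\begin{lem}\label{lem:equidistribution}
Let $p\leq X$ be large, and let $x\in Y(\F_\p)$ be non-exceptional. The probability that $x$ satisfies both equations $u^{16r}=a$ and $v^{16r}=b$ is $p^{-2}+O(p^{-3})$.
\end{lem}

\begin{proof}
We may assume that $p\nmid2q$. Let $e_1,\ldots,e_N$ be the basis of $R_{8r}$, and write $\langle\cdot\rangle$ for the distance to the nearest integer. Let $h\in\F_p^\times$. By Lemma~\ref{lem:exceptional}, there is $a'\in R_{8r}$ with $hq\,a'(x)=(p-1)/2$ and $\|a'\|\ll p^{2/M}$. Then
\[
\frac13\leq\Bigl\langle\frac{hq\,a'(x)}p\Bigr\rangle\leq N\|a'\|\max_i\Bigl\langle\frac{hq\,e_i(x)}p\Bigr\rangle.
\]
So $\langle hq\,e_i(x)/p\rangle\gg p^{-2/M}$ for some $i$. Summing a geometric series gives $|\E\exp(2\pi i\alpha y_1)|\leq(2H\langle\alpha\rangle)^{-2M}$ for $\alpha\in\mathbb{R}\setminus\Z$, and likewise for the other coordinates. By independence,
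\[
\bigl|\E\exp\bigl(2\pi i\,h\,a(x)/p\bigr)\bigr|\ll\bigl(p^{2/M}/H\bigr)^{2M}\leq X^{-2}\leq p^{-2}.
\]
By Fourier inversion, $a(x)$ takes each value in $\F_p$ with probability $p^{-1}+O(p^{-2})$. The same holds for $b(x)$, which is independent of $a(x)$.
\end{proof}

\begin{prop}\label{prop:average}
We have
\[
\E\sideset{}{'}\sum_\p r_{K_s}(\p)W(\p)=\sideset{}{'}\sum_\p\frac{\#Y(\F_\p)}{p^2}\,W(\p)+O(T^{3/4}).
\]
\end{prop}

\begin{proof}
We may assume that $T$ is large. The primes $p\leq T$ contribute $O(\sqrt T)$ to both sides, so we only consider $T<p\leq X$.

Let $\rho_s(\p)$ be the number of $\OO_F$-algebra homomorphisms $\OO_s\to\F_\p$. These are the points of $Y(\F_\p)$ that satisfy the two equations. Both $\rho_s(\p)$ and $r_{K_s}(\p)$ are at most $d$, and they agree if $p\nmid\Delta_s$. By \eqref{eq:disc},
\[
\sum_{p\mid\Delta_s,\ p>T}\frac{\log p}{\sqrt p}\leq\frac{\log|\Delta_s|}{\sqrt T}\ll\sqrt T.
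\]
So we may replace $r_{K_s}$ by $\rho_s$. Write $\rho_s=\rho_s^0+\rho_s^1$, where $\rho_s^1$ counts the exceptional points.

By Lemmas~\ref{lem:exceptional} and~\ref{lem:equidistribution}, and since $\#Y(\F_\p)\leq rp^2$, we have
\[
\E\rho_s^0(\p)=\frac{\#Y(\F_\p)}{p^2}+O(p^{-3/4}).
\]
The error terms contribute $O\bigl(\sum_pp^{-5/4}\log p\bigr)=O(1)$.

It remains to bound $\rho_s^1$, which we do for each $s$ separately. Let $c\in R_r$ be nonzero. The homomorphisms from $\OO_s$ to finite prime fields that kill $c$ have distinct maximal ideals as kernels. By the Chinese remainder theorem, the product of the orders of their targets is at most $\#(\OO_s/c\OO_s)=|\N_{K_s/\Q}(c)|$. For $T\leq P\leq X$, Lemma~\ref{lem:orders} therefore gives
\[
\sideset{}{'}\sum_{P<p\leq2P}\rho_s^1(\p)\log p\leq\sum_{0<\|c\|\leq(2P)^{1/(4M)}}\log|\N_{K_s/\Q}(c)|\ll P^{1/4}T.
\]
So this range contributes $O(P^{-1/4}T)$ to $\sum'\rho_s^1(\p)|W(\p)|$. Summing over $P=T,2T,4T,\ldots$ gives $O(T^{3/4})$.
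\end{proof}

\section{Proof of the main results}\label{sec:proof}

Throughout this section, we assume $(\mathrm{RH}_\psi)$.

\subsection{A uniform bound for surfaces}

\begin{thm}\label{thm:uniform}
There is a constant $C_1$, depending only on $F$ and $\psi$, such that for every surface $Y$ as in Section~\ref{subsec:models},
\[
\Bigl|\E Z(K_s)+2\sideset{}{'}\sum_\p\Bigl(\frac{\#Y(\F_\p)}{p^2}-1\Bigr)W(\p)\Bigr|\leq C_1T+O_Y(T^{3/4}).
\]
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:explicit} to each $K_s$, using \eqref{eq:disc}. Then take expectations and use Proposition~\ref{prop:average}. We can take $C_1=C_0+50000$.
\end{proof}

\subsection{The case of abelian varieties}

\begin{lem}\label{lem:Lefschetz}
For every $m\geq1$, there is a surface $Y_m$ as in Section~\ref{subsec:models} such that
\[
\#Y_m(\F_\p)=\N\p^2-m\lambda_A(\p)\,\N\p^{3/2}+O_{A,m}(\N\p).
\]
\end{lem}

\begin{proof}
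Embed $A^m\times\mathbb{P}^2$ in a projective space. By Bertini's theorem, it has a smooth linear section $S$ of dimension $2$ defined over $F$. By the weak Lefschetz theorem, $S$ is geometrically connected, and $\HH^1(S)\simeq\HH^1(A)^{\oplus m}$ as $\ell$-adic Galois representations.

Let $\p$ be a good prime, and let $\alpha$ run over the eigenvalues of Frobenius on $\HH^1(S)$. By Poincar\'e duality, the eigenvalues on $\HH^3(S)$ are $\N\p^2/\alpha=\N\p\cdot\overline\alpha$. Their sum is $m\lambda_A(\p)\N\p^{3/2}$. The traces on $\HH^i(S)$ for $i\leq2$ are $O(\N\p)$ by \cite{Deligne}. So the trace formula gives the stated count for $S$. Passing to a birational model changes the count by $O(\N\p)$.
\end{proof}

We put
\[
S_A(T,t)=\re\sum_\p\lambda_A(\p)\psi(\p)\frac{\log\N\p}{\N\p^{1+it}}\,\phi(\log\N\p),
\]
which makes sense for all $T>0$.

\begin{thm}\label{thm:positivity}
For every $\varepsilon>0$, we have $S_A(T,t)\geq-\varepsilon T-O_{A,\varepsilon}(1)$, uniformly for $T>0$ and $|t|\leq1$.
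\end{thm}

\begin{proof}
The primes of $F$ whose norm is not prime contribute $O_A(1)$ to $S_A(T,t)$. By Lemma~\ref{lem:Lefschetz}, the sum over $\p$ in Theorem~\ref{thm:uniform} for $Y_m$ is $-mS_A(T,t)+O_{A,m}(1)$. Hence, for $T\geq2$,
\begin{equation}\label{eq:key}
\Bigl|S_A(T,t)-\frac1{2m}\,\E Z(K_s)\Bigr|\leq\frac{C_1}{2m}\,T+O_{A,m}(T^{3/4}),
\end{equation}
where the fields $K_s$ are those attached to $Y_m$. We have $Z(K_s)\geq0$, and $C_1$ does not depend on $m$. It remains to fix $m\geq C_1/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\re z>0$, let
\[
D(z)=\sum_\p\lambda_A(\p)\psi(\p)\frac{\log\N\p}{\N\p^{1+z}}.
\]
Then $|D(z)|\leq2g/\re z+O(1)$ for $0<\re z\leq1$, and
\begin{equation}\label{eq:integral}
\sum_\p\frac{\lambda_A(\p)\psi(\p)}{\N\p^{1+\delta}}=\int_\delta^1D(x)\,\mathrm{d}x+O(1).
\end{equation}

We begin with the real part. For $y\geq0$, we have $e^{-\delta y}=\delta^2\int_0^\infty\max(0,T-y)e^{-\delta T}\,\mathrm{d}T$. So Theorem~\ref{thm:positivity} gives, for every $\varepsilon>0$ and all $|t|\leq1$,
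\begin{equation}\label{eq:realpart}
\re D(\delta+it)=\delta^2\int_0^\infty T\,S_A(T,t)\,e^{-\delta T}\,\mathrm{d}T\geq-\frac{2\varepsilon}\delta-O_{A,\varepsilon}(1).
\end{equation}
By \eqref{eq:integral}, all limit points in the first statement have non-negative real part.

We turn to the imaginary part. As $\delta\to0^+$, the functions $z\mapsto\delta D(\delta z)$ form a normal family on $\re z>0$. Any limit $h$ satisfies $|h(z)|\leq2g/\re z$, and $\re h\geq0$ by \eqref{eq:realpart}. By the Herglotz--Nevanlinna representation,
\[
h(z)=\int_{\mathbb{R}}\frac{\mathrm{d}\mu(\gamma)}{z-i\gamma}
\]
for a positive measure $\mu$ of mass at most $2g$. For any $B>1$, it follows that
\[
\Bigl|\int_1^B\im h(x)\,\mathrm{d}x\Bigr|\leq\int_{\mathbb{R}}\bigl|\arg(B-i\gamma)-\arg(1-i\gamma)\bigr|\,\mathrm{d}\mu(\gamma)\leq\pi g.
\]
Hence, for fixed $B$ and all small $\delta$, we have $\bigl|\int_\delta^{B\delta}\im D(x)\,\mathrm{d}x\bigr|\leq\pi g+1$. Cutting $[\delta,1]$ into intervals of ratio $B$, we obtain
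\[
\Bigl|\int_\delta^1\im D(x)\,\mathrm{d}x\Bigr|\leq(\pi g+1)\frac{\log(1/\delta)}{\log B}+O_{A,B}(1).
\]
As $B$ is arbitrary, all limit points are real. This proves the first statement.

The hypothesis $(\mathrm{RH}_\psi)$ is unchanged when $\psi$ is multiplied by $\N(\cdot)^{-it}$, for any real $t$. So the second statement follows from the first and \eqref{eq:logL}.
\end{proof}

\begin{rek}\label{rek:poles}
The estimate \eqref{eq:key} is two-sided. It shows that
\[
\limsup_{T\to\infty}\frac{S_A(T,0)}T=\lim_{m\to\infty}\frac1{2m}\limsup_{T\to\infty}\frac{\E Z(K_s)}T,
\]
where $Z$ is taken at $t=0$. The quotient $Z(K_s)/T$ is a smoothed count of the zeros of $L(\psi_{K_s},\cdot)$ within about $1/T$ of the central point. To prove that the limit in Theorem~\ref{thm:main} is $0$, it would suffice to show that this count is $o(m)$ on average. We do not know how to do this. Over a function field, a constant abelian variety does have poles on the edge, so an argument that excludes them has to distinguish that case.
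\end{rek}

\subsection{The case of arbitrary varieties}

\begin{proof}[Proof of Corollary~\ref{cor:LW}]
Let $A$ be the Albanese variety of a smooth projective variety birational to $V$, and let $g=\dim A$. As in the proof of Lemma~\ref{lem:Lefschetz}, we have $e(\p)=-\lambda_A(\p)+O(\N\p^{-1/2})$.

\textbf{1.} The inequality is Theorem~\ref{thm:main} with $\psi=1$. Let $\eta$ be the lower Dirichlet density of the primes with $e(\p)\leq\varepsilon$. Since $e(\p)\geq-2g-o(1)$, we get $\varepsilon(1-\eta)-2g\eta\leq0$. So $\eta\geq\varepsilon/(2g+\varepsilon)$.

\textbf{2.} The difference between the characteristic functions of $\mathfrak{c}$ and $\mathfrak{c}^{-1}$ changes sign under inversion. It is therefore a linear combination of the functions $\im\chi$, where $\chi$ runs over the characters of the ray class group. As $\lambda_A(\p)$ is real, Theorem~\ref{thm:main} gives $\sum_\p\lambda_A(\p)\im\chi(\p)\,\N\p^{-1-\delta}=o(\log(1/\delta))$ for each $\chi$.
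\end{proof}

\subsection{The case of fourth Airy moments}

\begin{proof}[Proof of Corollary~\ref{cor:Airy}]
Let $(\epsilon_1,\ldots,\epsilon_4)=(1,1,-1,-1)$. In the plane $\sum\epsilon_ix_i=0$ of $\mathbb{P}^3$, let $\mathcal{C}$ be the curve $\sum\epsilon_ix_i^{n+1}=0$. The affine cone over $\mathcal{C}$ has $1+(p-1)\#\mathcal{C}(\F_p)$ points. By the orthogonality of characters,
\[
p^3(p-1)\mu_n(p)=p^2\bigl(1+(p-1)\#\mathcal{C}(\F_p)\bigr)-p^4,
\]
that is, $\mu_n(p)=(\#\mathcal{C}(\F_p)-p-1)/p$.

The curve $\mathcal{C}$ contains the lines $x_1=x_3$ and $x_1=x_4$. For even $n$, it also contains the line $x_1=-x_2$. Let $C_n$ be the curve of degree $n+1-c_n$ that remains after removing these $c_n$ lines. We claim that $C_n$ is smooth over $\mathbb{C}$.

At a singular point $x$ of $\mathcal{C}$, all the $x_i^n$ are equal, and we scale them to be $1$. The relation $x_1+x_2=x_3+x_4$ between complex numbers of modulus $1$ forces $\{x_1,x_2\}=\{x_3,x_4\}$ or $x_1=-x_2$. The second case requires $n$ to be even. So $x$ lies on one of the $c_n$ lines. The Hessian at $x$ is a nonzero multiple of the non-degenerate form $\sum\epsilon_ix_i^{-1}\xi_i^2$. For this form, $x$ is isotropic and $x^\perp$ is the hyperplane $\sum\epsilon_i\xi_i=0$. The induced form on $x^\perp/\mathbb{C}x$ is non-degenerate, so $x$ is a node of $\mathcal{C}$. A singular point of $C_n$ would lie on one of the lines and would have multiplicity at least $3$ on $\mathcal{C}$. This proves the claim.

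In particular, $C_n$ is geometrically integral, and $\#\mathcal{C}(\F_p)=c_np+\#C_n(\F_p)+O_n(1)$. Therefore,
\[
\sqrt p\,\bigl(\mu_n(p)-c_n\bigr)=\frac{\#C_n(\F_p)-p}{\sqrt p}+O_n(p^{-1/2}),
\]
and we apply Corollary~\ref{cor:LW} to $C_n$.
\end{proof}

\end{document}
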